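# Every poset has a Turán density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{La}(n,P)$ be the largest size of a family of subsets of $[n]$ containing no copy of the poset $P$. We prove that $\mathrm{La}(n,P)/\binom n{\lfloor n/2\rfloor}$ converges for every finite poset $P$, answering a question of Griggs and Lu. The limit is approached by families on a bounded number of consecutive levels. We also prove that the number of $P$-free families is $2^{(1+o(1))\mathrm{La}(n,P)}$ whenever $P$ is not an antichain. All these results hold for induced copies as well.

## 1. Introduction

A *weak copy* of a poset $P$ in a family $F\subseteq 2^{[n]}$ is the image of an order-preserving injection $P\to F$. The copy is *induced* if the injection also preserves non-relations. Let $\mathrm{La}(n,P)$ and $\mathrm{La}^*(n,P)$ be the largest sizes of families with no weak copy and with no induced copy of $P$, respectively. Put $N_n=\binom n{\lfloor n/2\rfloor}$.

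Nagy [17] records the central conjecture of the area: $\lim \mathrm{La}(n,P)/N_n$ is an integer for every $P$. It goes back to Bukh [5] and Griggs and Lu [9], and makes two assertions: that the limit exists, and that it is an integer. Existence is posed as a separate question in [9].

### Previous results

- **Order of magnitude.** Methuku and Pálvölgyi [15] proved $\mathrm{La}^*(n,P)=O_P(N_n)$, and Méroueh [14] proved the corresponding bound on the Lubell mass. Nagy [17] proved an $O(N_n)$ bound for configurations with size restrictions.
- **Integrality fails.** Ellis, Ivan and Leader [6] disproved the Bukh–Griggs–Lu conjecture. For the diamond $2^{[2]}$, Tompkins [19] proved $\liminf \mathrm{La}(n,2^{[2]})/N_n\ge 2.1479$. Grósz, Methuku and Tompkins [10] proved that the limit superior is at most $(3+\sqrt2)/2<2.2072$.
- **Existence.** The limit is known for special classes, notably tree posets [4, 5]. Its existence was open even for the diamond (see [8]). Ai, Liu and Song [1] recently proved existence for a restricted problem, in which $P$ is graded of height $h$ and the family lies in $h$ consecutive middle levels.
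- **Counting.** Gerbner, Nagy, Patkós and Vizer [7] posed counting and random versions of the conjecture. Sharp counting exponents are known for trees [2, 11] and for the restricted problem of [1]. For a general non-antichain $P$, Jiang, Longbrake and Yepremyan [12] showed that there are $2^{O(\mathrm{La}^*(n,P))}$ induced-$P$-free families, and asked for the sharp constant in the exponent.

### New results

For $X\subseteq 2^V$, let $\alpha_s(X)$ be the proportion of $s$-subsets of $V$ that lie in $X$. The *Lubell mass* is $\lambda(X)=\sum_s\alpha_s(X)$, so $\lambda(F)\ge |F|/N_n$ for $F\subseteq2^{[n]}$. Call $F$ *central* if all its sets have sizes in $[n/4,3n/4]$.

A *proper hereditary class* $\mathcal H$ is a class of finite posets that contains the empty poset, is closed under isomorphism and taking induced subposets, and omits some poset. Forbidding any nonempty collection of nonempty posets, weakly or as induced subposets, gives such a class.

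Let $\mathrm{La}(n,\mathcal H)$ be the largest size of a family in $2^{[n]}$ that belongs to $\mathcal H$ when ordered by inclusion. Define $\mathrm{La}_W(n,\mathcal H)$ in the same way, allowing only sets whose size is within $W$ of $\lfloor n/2\rfloor$.

**Theorem 1.** *For every proper hereditary class $\mathcal H$, the limit*
$$\pi(\mathcal H)=\lim_{n\to\infty}\mathrm{La}(n,\mathcal H)/N_n$$
*exists and is finite. Moreover:*

*(a) $\pi(\mathcal H)=\lim_{W\to\infty}\lim_{n\to\infty}\mathrm{La}_W(n,\mathcal H)/N_n$.*

*(b) For every $\varepsilon>0$ there is $p$ such that, for large $n$, every central $F\subseteq2^{[n]}$ with $\lambda(F)\ge\pi(\mathcal H)+\varepsilon$ has a subfamily of at most $p$ sets that is not in $\mathcal H$.*

In particular, $\mathrm{La}(n,P)/N_n$ and $\mathrm{La}^*(n,P)/N_n$ converge for every $P$. This settles the remaining half of the conjecture. For the diamond, the limit exists and lies in $[2.1479,\,2.2072]$.

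**Theorem 2.** *For every proper hereditary class $\mathcal H$, the number of families in $2^{[n]}$ that belong to $\mathcal H$ is $2^{(\pi(\mathcal H)+o(1))N_n}$.*

*Suppose further that $\mathcal H$ is defined by forbidding posets with at most $p$ elements, where $p\ge2$. Keep each subset of $[n]$ independently with probability $q\ge n^{-1/(4p)}$. Then with high probability, the largest family of kept sets that belongs to $\mathcal H$ has size $(\pi(\mathcal H)+o(1))qN_n$.*

If $P$ is not an antichain, its weak and induced densities are at least $1$. Hence there are $2^{(1+o(1))\mathrm{La}(n,P)}$ weakly $P$-free families and $2^{(1+o(1))\mathrm{La}^*(n,P)}$ induced-$P$-free families.

The usual averaging proof that Turán densities exist does not apply here. A family may be spread over many levels, and its restriction to a smaller cube then need not lie near the middle of that cube. The following compression theorem removes this obstacle.

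**Theorem 3.** *Let $P$ be a finite poset and let $0<\Lambda'<\Lambda$. Let $F_\nu\subseteq2^{[n_\nu]}$ be central induced-$P$-free families with $n_\nu\to\infty$ and $\lambda(F_\nu)\ge\Lambda$. Then there is $W$ such that, for every $m\ge2W$, some $G\subseteq2^{[m]}$ has these properties:*

- *all its sets have sizes in $\{\lfloor m/2\rfloor+1,\dots,\lfloor m/2\rfloor+W\}$;*
- *$\lambda(G)\ge\Lambda'$;*
- *infinitely many $F_\nu$ contain an induced copy of $G$.*

Section 2 shows that, locally, an induced-$P$-free family lies mostly in a few thin "sheets". Section 3 shows that the mean height of a sheet is almost linear in a few randomly chosen coordinates. The main new step is Section 4, where we splice independent copies of a random sheet so that its height stays within a constant of its mean. Section 5 combines these steps, and Sections 6 and 7 deduce Theorems 1 and 2.

## 2. Local structure of induced-$P$-free families

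An *interval* is a family $\{Z:A\subseteq Z\subseteq B\}$. It has bottom $A$, top $B$ and dimension $|B\setminus A|$. Let $Q(s,D)$ be a uniformly random interval of $2^{[n]}$ with bottom of size $s$ and dimension $D$.

We use the following theorem. Its relevance to induced subposets was discovered in [15].

**Theorem (Klazar–Marcus [13]).** *Let $<_1,\dots,<_d$ be linear orders on a finite set $P$, with $d\ge2$. There is $c$ such that every subset of $[h]^d$ with more than $ch^{d-1}$ points contains points $v^u$ $(u\in P)$ satisfying $v^u_i<v^{u'}_i$ whenever $u<_iu'$.*

**Lemma 4.** *For every $P$ there is $C$ such that, for every $D\ge1$ and $n\ge n_0(P,D)$, every central induced-$P$-free $F\subseteq2^{[n]}$ satisfies*
$$\sum_{s=0}^{n-D}\Pr\big(Q(s,D)\cap F\ne\emptyset\big)\le CD.$$
*In particular, $\lambda(F)\le C$ for large $n$.*

*Proof.* Write the order of $P$ as an intersection of $d\ge2$ linear orders. Put $h=\lfloor n/(dD)\rfloor$, and choose disjoint $D$-sets $J_{i,l}\subseteq[n]$, for $i\in[d]$ and $l\in[h]$, uniformly at random. For $v\in[h]^d$, let $Q_v$ be the interval with bottom $\bigcup_i\bigcup_{l<v_i}J_{i,l}$ and top $\bigcup_i\bigcup_{l\le v_i}J_{i,l}$.

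If $v_i<v'_i$ for all $i$, then every member of $Q_v$ is contained in every member of $Q_{v'}$. If $v_i\ge v_i'+2$ for some $i$, then no such containment holds. Apply the Klazar–Marcus theorem within each of the $2^d$ parity classes of $[h]^d$. Since $F$ is induced-$P$-free, at most $2^dch^{d-1}$ of the intervals $Q_v$ meet $F$.

If $\sum_i(v_i-1)=\ell$, then $Q_v$ is distributed as $Q(D\ell,dD)$. For each integer $\ell\in[dh/5,4dh/5]$ there are $\Omega_d(h^{d-1})$ such $v$, since $v_1,\dots,v_{d-1}$ may be chosen freely within $h/(10d)$ of $\ell/d$. Hence
$$\sum_{dh/5\le\ell\le4dh/5}\Pr\big(Q(D\ell,dD)\cap F\neq\emptyset\big)\le C$$
for some $C=C(P)$.

If $Q(s,D)$ can meet $F$ and $n$ is large, then $\ell=\lfloor s/D\rfloor$ lies in this range. Taking all endpoints on one random maximal chain couples the intervals so that $Q(s,D)\subseteq Q(D\ell,dD)$. Each $\ell$ arises from at most $D$ values of $s$, which gives the bound. The last assertion follows from the case $D=1$. ∎

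Now let $F_\nu$ be as in Theorem 3. Choose $f\in F_\nu$ with probability proportional to $\binom{n_\nu}{|f|}^{-1}$, and let $e_1,e_2,\dots$ be a uniformly random ordering of $f$. For $K\le D\le n_\nu/4$, let $\theta_\nu(K,D)$ be the probability that some $f'\in F_\nu$ satisfies
$$f\setminus\{e_1,\dots,e_D\}\subseteq f'\subseteq f\setminus\{e_1,\dots,e_K\}.$$

**Lemma 5.** *After passing to a subsequence, the following holds. For every $\delta>0$ there is $K\ge1$ such that $\lim_\nu\theta_\nu(K,D)<\delta$ for every $D\ge K$.*

*Proof.* Let
$$\mathcal X_\nu=\big\{S\subseteq[\lfloor n_\nu/4\rfloor]:\ f\setminus\{e_i:i\in S\}\in F_\nu\big\}.$$
Families of finite subsets of $\mathbb N$ form a compact metrizable space in the product topology. So we may assume that $\mathcal X_\nu$ converges in distribution to some $\mathcal X$. Two properties pass to the limit through the finite-dimensional distributions:

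1. Almost surely, $\mathcal X$ contains no induced copy of the dual of $P$.
2. For every injection $\iota:\mathbb N\to\mathbb N$, the family $\{S:\iota(S)\in\mathcal X\}$ has the same distribution as $\mathcal X$.

For disjoint finite $A,B\subseteq\mathbb N$, let $E(A,B)$ be the event that some member of $\mathcal X$ contains $A$ and avoids $B$. Clearly $E(A,B)\subseteq E(A,\emptyset)$. These events have equal probability, by property 2 applied to a bijection $\mathbb N\to\mathbb N\setminus B$ that fixes $A$ pointwise. Thus they agree almost surely.

Suppose that $\bigcap_KE([K],\emptyset)$ has positive probability. Then, with positive probability, all the events $E(A,B)$ hold. Write the dual of $P$ as $([p],\preceq)$, numbered along a linear extension. We can successively choose $S_1,\dots,S_p\in\mathcal X$ with
$$S_i\supseteq\bigcup_{j\prec i}S_j,\qquad S_i\cap[p]=\{j:j\preceq i\}.$$
Then $S_j\subseteq S_i$ if and only if $j\preceq i$, contradicting property 1.

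Therefore $\Pr(E([K],\emptyset))\to0$ as $K\to\infty$. Finally,
$$\lim_\nu\theta_\nu(K,D)=\Pr\big(\exists S\in\mathcal X:[K]\subseteq S\subseteq[D]\big)\le\Pr(E([K],\emptyset)).\qquad∎$$

## 3. Fixing a few random coordinates

Let $M$ be large and put $g=\lceil M^{3/4}\rceil$. Let $\zeta$ be uniform on $\{g,\dots,2g-1\}$, and define
$$\psi(t)=\Pr(\zeta\le t\le M-\zeta).$$
The function $\psi$ vanishes outside $[g,M-g]$, equals $1$ on $[2g,M-2g]$, and satisfies $|\psi(t+1)-\psi(t)|\le1/g$. For a family $X$ on a ground set of size at least $M$, define the smoothed Lubell mass
$$\Psi(X)=\sum_t\psi(t)\alpha_t(X)\le\lambda(X).$$

Let $|V|=M+k$, where $1\le k\le M$. Choose distinct $i_1,\dots,i_k\in V$ uniformly at random, and let $J$ be the set of the remaining $M$ elements. For $x\subseteq[k]$ and $X\subseteq2^V$, put
$$I_x=\{i_b:b\in x\},\qquad X_x=\{z\subseteq J:z\cup I_x\in X\}\subseteq2^J.$$

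**Lemma 6.** *There are numbers $\delta_M\to0$ with the following properties.*

*(a) For every $X\subseteq2^V$ and $x\subseteq[k]$,*
$$\mathbb E|\Psi(X_x)-\Psi(X)|\le k\delta_M(\lambda(X)+1).$$

*(b) For every up-set $U\subseteq2^V$ there are random variables $w_1,\dots,w_k\ge0$, with $w_b$ determined by $U$ and $i_b$, such that $\mathbb Ew_b\le1$ and, for every $x\subseteq[k]$,*
$$\mathbb E\Big|\Psi(U_x)-\Psi(U_\emptyset)-\sum_{b\in x}w_b\Big|\le2k^2\delta_M.$$

*Proof.* We first fix one coordinate, using the argument behind the standard level-one inequality. Let $X$ be a family on a ground set of size $q$, with $M<q\le2M$. Let $z$ be a uniform $s$-set, where $g\le s\le q-g$, and put
$$c_v=\mathbb E\big[1_X(z)(1_{v\in z}-s/q)\big],\qquad V_+=\{v:c_v>0\}.$$
Hoeffding's inequality for sampling without replacement says that $|z\cap V_+|$ exceeds its mean by $u$ with probability at most $e^{-2u^2/s}$. Take $u=M^{2/3}$. Since $\sum_vc_v=0$,
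$$\sum_v|c_v|=2\,\mathbb E\big[1_X(z)(|z\cap V_+|-s|V_+|/q)\big]\le2M^{2/3}\alpha_s(X)+4Me^{-M^{1/3}}.$$
Conditioning on $v\in z$ changes $\Pr(z\in X)$ by $qc_v/s$. Conditioning on $v\notin z$ changes it by $-qc_v/(q-s)$. For uniform $v$, either change has mean absolute value at most $g^{-1}\sum_v|c_v|$.

Let $X^0=\{z:v\notin z\in X\}$ and $X^1=\{z\setminus\{v\}:v\in z\in X\}$, both on the ground set with $v$ removed. Apply the preceding estimate with $s=t$ for $X^0$ and with $s=t+1$ for $X^1$, and sum with weights $\psi(t)$. The shift of index in the second case costs at most $\lambda(X)/g$. We obtain, for $e\in\{0,1\}$,
$$\mathbb E|\Psi(X^e)-\Psi(X)|\le\delta_M(\lambda(X)+1),\qquad\delta_M=3M^{-1/12}+4M^2e^{-M^{1/3}}.$$
Also $\mathbb E\lambda(X^e)\le\lambda(X)$. Fixing the $k$ coordinates one at a time proves (a).

For (b), put
$$\partial_bU=\{z\subseteq V\setminus\{i_b\}:z\notin U,\ z\cup\{i_b\}\in U\},\qquad w_b=\Psi(\partial_bU).$$
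Then
$$\mathbb Ew_b\le\mathbb E\lambda(\partial_bU)=\sum_{s<|V|}\big(\alpha_{s+1}(U)-\alpha_s(U)\big)\le1.$$
For $b\notin x$ we have $\Psi(U_{x\cup\{b\}})-\Psi(U_x)=\Psi((\partial_bU)_x)$. Condition on $i_b$ and apply (a) to the other $k-1$ coordinates. This shows that the increment differs from $w_b$ by at most $2k\delta_M$ in mean absolute value. Adding the elements of $x$ one at a time proves (b). ∎

## 4. Flattening a random sheet

Fix a finite poset $\Omega$ and an integer $K\ge1$. A *sheet* consists of:

- a *height function* $T:\Omega\to\mathbb Z$, with $T(x)\ge T(x')$ whenever $x\le x'$;
- a set of *marked* pairs $(x,t)\in\Omega\times\mathbb Z$, each satisfying $T(x)\le t<T(x)+K$;
- a *label* on every marked pair, subject to the following rule.

> **Consistency.** If $x\le x'$ and both $(x,t)$ and $(x',t)$ are marked, then they have the same label.

Let $\omega(x)\le K$ be the number of $t$ for which $(x,t)$ is marked. A sheet *inherits its labels* from a collection of sheets if, for every $x$, each label it uses at $x$ is used at $x$ by some sheet in the collection. All random sheets below take finitely many values.

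**Lemma 7 (averaging two sheets).** *Take two sheets, with heights $T_1,T_2$ and mark counts $\omega_1,\omega_2$, and an integer $S\ge K$. There is a random sheet, inheriting its labels from them, such that for every $x$,*
$$\mathbb ET(x)=\frac{T_1(x)+T_2(x)}2,\qquad|T(x)-\mathbb ET(x)|\le\frac S2,$$
$$\mathbb E\omega(x)\ge\frac{\omega_1(x)+\omega_2(x)}2-\frac{4K^2}S.$$

*Proof.* Choose $u\in\{0,\dots,S-1\}$ and $\kappa\in\{-1,0\}$ uniformly and independently. Put
$$c_1(x,t)=\Big\lfloor\frac{t-T_1(x)-u}S\Big\rfloor,\qquad c_2(x,t)=\Big\lfloor\frac{t-T_2(x)+u}S\Big\rfloor,\qquad c=c_1+c_2.$$
Both $c_1$ and $c_2$ are nondecreasing in $x$ and in $t$. Hence
$$T(x)=\min\{t:c(x,t)\ge\kappa\}$$
is a height function.

*Heights.* As functions of $t$, the functions $c_1$ and $c_2$ jump by one at the points of the progressions
$$T_1(x)+u+S\mathbb Z\qquad\text{and}\qquad T_2(x)-u+S\mathbb Z,$$
respectively. Choose an integer $l$ such that $b_1=T_1(x)+u+lS$ and $b_2=T_2(x)-u-lS$ satisfy $|b_1-b_2|\le S$. Then
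$$c(x,t)=\lfloor(t-b_1)/S\rfloor+\lfloor(t-b_2)/S\rfloor.$$
It follows that $T(x)=\min(b_1,b_2)$ if $\kappa=-1$, and $T(x)=\max(b_1,b_2)$ if $\kappa=0$. This proves the first two assertions.

*Marks.* Call $x$ *clean* if its two progressions are at distance at least $K$ from each other. The variable $2u$ takes each residue modulo $S$ with probability at most $2/S$. So $x$ is clean with probability at least $1-4K/S$.

If $x$ is not clean, place no marks at $x$. If $x$ is clean, then $T(x)$ lies in exactly one progression, say the $i$th. Call $i$ the *owner* of $x$ and $s=T(x)-T_i(x)$ its *shift*. Mark $(x,t)$ exactly when $(x,t-s)$ is marked in sheet $i$, and copy the label.

For a fixed $u$ that makes $x$ clean, the two values of $\kappa$ give the two different owners. This proves the bound on $\mathbb E\omega(x)$.

*Consistency.* Suppose that $(x,t)$ is marked. Then $T(x)$ is the only point of either progression in $(t-K,t]$, so
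$$c(x,t)=\kappa,\qquad c(x,t-K)=\kappa-1.$$
The owner is the index $i$ with $c_i(x,t)>c_i(x,t-K)$. The shift is $u+Sc_1(x,t)$ if $i=1$, and $-u+Sc_2(x,t)$ if $i=2$.

Now suppose that $x\le x'$ and that $(x',t)$ is also marked. Then $c$ takes equal values at $x$ and $x'$, both at time $t$ and at time $t-K$. Each of $c_1,c_2$ is nondecreasing in $x$, so each of them also takes equal values at $x$ and $x'$ at these times. Thus $x$ and $x'$ have the same owner and the same shift. Consistency of the owner's sheet shows that the two labels agree. ∎

**Lemma 8 (flattening).** *For every $K$ and $0<\eta\le1$ there is $B=B(K,\eta)$ with the following property. Take any random sheet on any finite poset, with height $T_0$ and mark count $\omega_0$, and put $\mu(x)=\mathbb ET_0(x)$. Then there is a random sheet, inheriting its labels from the possible values of the given one, such that:*

- *every marked pair satisfies $|t-\mu(x)|\le B$;*
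- *$\mathbb E\omega(x)\ge\mathbb E\omega_0(x)-\eta$ for every $x$.*

*Proof.* Apply Lemma 7 with parameter $S$ to two independent copies of a random sheet. At every $x$, this preserves the mean height and lowers the mean mark count by at most $4K^2/S$. If the height had variance $\sigma^2$, the new height has variance at most $\sigma^2/2+S^2/4$.

Put $S_0=\lceil16K^2/\eta\rceil$. Perform this operation $d$ times, with $S=S_0i^2$ for $i=d,d-1,\dots,1$ in that order. The total loss in the mean mark count is at most $(4K^2/S_0)\sum_i i^{-2}\le\eta/2$. The final variance is at most
$$2^{-d}\operatorname{Var}T_0(x)+\frac{S_0^2}2\sum_{i\ge1}\frac{i^4}{2^i}=2^{-d}\operatorname{Var}T_0(x)+75S_0^2.$$
For large $d$, this is at most $76S_0^2$ for all $x$.

Finally, erase all marks with $|t-\mu(x)|>B$. By Chebyshev's inequality, the mean loss at $x$ is at most $76KS_0^2/(B-K)^2$. Choose $B>K$ so that this is at most $\eta/2$. ∎

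The constant $B$ depends neither on $\Omega$ nor on the size of the original fluctuations. This is what makes $W$ independent of $m$ in Theorem 3.

## 5. Proof of Theorem 3

### Constants

Pass to the subsequence given by Lemma 5, and take $C$ from Lemma 4. Choose $0<\varepsilon<1/4$ so small that
$$\Lambda_1:=\frac{1-2\varepsilon}{1+\varepsilon}\Lambda-3C\varepsilon\quad\text{satisfies}\quad(1-2\varepsilon)(\Lambda_1-2\varepsilon)-2\varepsilon\ge\Lambda'.$$
Take $K$ from Lemma 5 with $\delta=\varepsilon^2$. Put
$$r=\lceil\Lambda/\varepsilon\rceil,\qquad R=\lceil2Kr/\varepsilon\rceil,\qquad\eta=\varepsilon^2/r,$$
$$B=B(K,\eta),\qquad L=\lceil(2B+5)/\varepsilon\rceil,\qquad W=rL.$$

Now let $m\ge2W$ be arbitrary, and put $k=\lceil mR(mR+1)^r/\varepsilon\rceil$. With the notation of Section 3, choose $M\ge k$ so large that
$$g\ge2kK,\qquad4g\le\varepsilon M,\qquad\xi:=2^k\Big(\frac{k(2K+1)}\eta+2k^2\Big)\delta_M\le\frac{\varepsilon^2}{4K}.$$
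Put $D=M+k$. Let $\nu$ be so large that $n=n_\nu\ge4D$, Lemma 4 applies to $F=F_\nu$ with this $D$, and $\theta_\nu(K,D)\le\varepsilon^2$.

We find an induced copy of a suitable $G$ in every such $F$. This suffices, because there are only finitely many families $G\subseteq2^{[m]}$.

### Step 1: random blocks

Choose $o\in\{0,\dots,M-1\}$ uniformly, and independently order $[n]$ at random. Let $i_1,\dots,i_k$ be the first $k$ elements, forming a set $I$. Let $J_0$ consist of the next $o$ elements. Cut the rest into consecutive $M$-sets $J_1,J_2,\dots$, ignoring any remainder. For $j\ge1$, put
$$A_j=J_0\cup\dots\cup J_{j-1},\qquad V_j=J_j\cup I,\qquad F_j=\{z\subseteq V_j:A_j\cup z\in F\}.$$
Let $Q_j$ be the interval from $A_j$ to $A_j\cup V_j$. Each $s\in\{0,\dots,n-D\}$ occurs as some $|A_j|$ with probability $1/M$. So for every function $\phi$ of intervals,
$$\mathbb E\sum_j\phi(Q_j)=\frac1M\sum_{s=0}^{n-D}\mathbb E\phi(Q(s,D)).\tag{1}$$
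By Lemma 4,
$$\mathbb E\,|\{j:F_j\ne\emptyset\}|\le2C.\tag{2}$$
Since $F$ is central and $n\ge4D$, equation (1) also gives
$$\mathbb E\sum_j\Psi(F_j)=\frac{\lambda(F)}M\sum_t\psi(t)\ge(1-\varepsilon)\lambda(F).\tag{3}$$

Let $U_j$ be the up-set of $2^{V_j}$ generated by $F_j$. Let $X_j$ consist of those $z\in F_j$ with $|z|\ge K$ for which deleting $K$ uniformly random elements of $z$ gives a member of $U_j$ with probability at most $\varepsilon$. Put $a_j=\Psi(X_j)$. All of these are determined by $Q_j$.

A maximal chain $(z_t)$ in $2^{V_j}$ has at most $K$ indices $t\ge K$ with $z_t\in U_j$ and $z_{t-K}\notin U_j$. Averaging over chains gives $(1-\varepsilon)\lambda(X_j)\le K$. Hence
$$a_j\le\lambda(X_j)\le2K.\tag{4}$$

We next bound the mass of $F_j\setminus X_j$. Fix $t\in[g,M-g]$. Let $z$ be a uniform $t$-subset of $V_j$, and let $z'$ be obtained from it by deleting $K$ random elements. Then
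$$\varepsilon\,\alpha_t(F_j\setminus X_j)\le\Pr(z\in F_j,\ z'\in U_j\mid Q_j).$$
When the interval is $Q(s,D)$, the set $f=A_j\cup z$ is a uniform $(s+t)$-set. For a random ordering $e_1,e_2,\dots$ of $f$, we may take $z=\{e_1,\dots,e_t\}$ and $z\setminus z'=\{e_1,\dots,e_K\}$. The event on the right then implies both that $f\in F$ and that the event defining $\theta_\nu(K,D)$ holds. Its probabilities, summed over $s$, are therefore at most $\lambda(F)\theta_\nu(K,D)\le\varepsilon^2\lambda(F)$.

By (1), we get $\mathbb E\sum_j\Psi(F_j\setminus X_j)\le\varepsilon\lambda(F)$. Together with (3), this gives
$$\mathbb E\sum_ja_j\ge(1-2\varepsilon)\Lambda.\tag{5}$$

### Step 2: selecting blocks

Conditional on $o$ and $Q_j$, the tuple $(i_1,\dots,i_k)$ is uniform in $V_j$. So Lemma 6 applies. Let $w_{j,b}$ be the variables it provides for $U_j$. Call $j$ *regular* if, for all $x\subseteq[k]$,
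$$\Psi((X_j)_x)\ge a_j-\eta,\qquad\Big|\Psi((U_j)_x)-\Psi((U_j)_\emptyset)-\sum_{b\in x}w_{j,b}\Big|\le1.\tag{6}$$
By Lemma 6, (4) and Markov's inequality, $j$ is irregular with conditional probability at most $\xi$.

Define
$$v_j=\frac{a_j}{\varepsilon+\frac1k\sum_bw_{j,b}}\le\frac{2K}\varepsilon.$$
Jensen's inequality gives $\mathbb E(v_j\mid o,Q_j)\ge a_j/(1+\varepsilon)$.

Call $j$ *useful* if it is regular and $v_j\ge\varepsilon$. Since $v_j=0$ when $F_j=\emptyset$, (2) shows that the expected sum of $v_j$ over the blocks that are not useful is at most
$$2C(\varepsilon+2K\xi/\varepsilon)\le3C\varepsilon.$$
By (5), some outcome has $\sum_{j\text{ useful}}v_j\ge\Lambda_1$. Fix this outcome.

If there are more than $r$ useful blocks, retain any $r$ of them; their sum is at least $r\varepsilon\ge\Lambda_1$. Otherwise retain all useful blocks.

### Step 3: selecting coordinates with equal slopes

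For $b\in[k]$, put $\Phi_b=\sum_ja_j/(w_{j,b}+\varepsilon)$, summing over the retained blocks. Then $0\le\Phi_b\le R$. By Jensen's inequality, the average of $\Phi_b$ is at least $\Lambda_1$. Hence at least $\varepsilon k/R$ indices satisfy $\Phi_b\ge\Lambda_1-\varepsilon$.

Classify these indices by the vector $\big(\lfloor m\min(w_{j,b},R)\rfloor\big)_j$. There are at most $(mR+1)^r$ classes, so one of them contains a set $\Gamma$ of $m$ indices.

Fix $b_0\in\Gamma$ and write $w_j=w_{j,b_0}$. Discard the blocks with $w_j\ge R$, which contribute at most $2Kr/R\le\varepsilon$ to $\Phi_{b_0}$. The remaining blocks satisfy
$$\sum_j\frac{a_j}{w_j+\varepsilon}\ge\Lambda_1-2\varepsilon,\qquad|w_{j,b}-w_j|\le\frac1m\quad(b\in\Gamma).\tag{7}$$

### Step 4: a flat sheet for each block

Fix a remaining block $j$. Let $Y_0\subset\dots\subset Y_M$ be a uniformly random maximal chain in $2^{J_j}$. Independently, choose $\zeta$ as in Section 3. Define a random sheet on $\Omega=2^\Gamma$ with height
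$$T(x)=\zeta+\big|\{t\in[\zeta,M-\zeta]:Y_t\cup I_x\notin U_j\}\big|.$$
Mark $(x,t)$, with label $A_j\cup Y_t$, when
$$\zeta\le t\le M-\zeta,\qquad Y_t\cup I_x\in X_j,\qquad Y_{t-K}\cup I_x\notin U_j.$$
Since $U_j$ is an up-set containing $X_j$, the function $T$ is order-reversing and every mark satisfies $T(x)\le t<T(x)+K$. Labels depend only on $t$, so consistency holds. Every label $y$ used at $x$ satisfies
$$A_j\subseteq y\subseteq A_j\cup J_j,\qquad y\cup I_x\in F.\tag{8}$$

The mean height $\mu(x)$ equals a constant minus $\Psi((U_j)_x)$. So (6) and (7) give
$$\big|\mu(x)-\mu(\emptyset)+w_j|x|\big|\le2.$$

Given $Y_t$, the set $Y_t\setminus Y_{t-K}$ is a uniform $K$-subset of $Y_t\cup I_x$ conditioned to avoid $I_x$. For $t\ge g$, this conditioning event has probability at least $1-kK/g\ge1/2$. Thus, when $Y_t\cup I_x\in X_j$, the last condition for marking fails with probability at most $2\varepsilon$. Therefore
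$$\mathbb E\omega(x)\ge(1-2\varepsilon)\Psi((X_j)_x)\ge(1-2\varepsilon)a_j-\eta.$$

Apply Lemma 8. The resulting random sheet still satisfies (8), and for every $x$ it has
$$\mathbb E\omega(x)\ge(1-2\varepsilon)a_j-2\eta.\tag{9}$$
Each of its marks satisfies
$$\big|t-\mu(\emptyset)+w_j|x|\big|\le B+2.\tag{10}$$

### Step 5: slicing and stacking

Split the levels $\lfloor m/2\rfloor+1,\dots,\lfloor m/2\rfloor+W$ of $2^\Gamma$ into $r$ bands of $L$ consecutive levels. Assign distinct bands to the remaining blocks, giving higher bands to larger $j$.

Let $G_{j,t}$ consist of those $x$ in the band of $j$ for which $(x,t)$ is marked in the flattened sheet of $j$. By (9), some outcome of this sheet satisfies
$$\sum_t\lambda(G_{j,t})\ge L\big((1-2\varepsilon)a_j-2\eta\big).$$
By (10), the family $G_{j,t}$ is nonempty for at most $w_jL+2B+5\le(w_j+\varepsilon)L$ values of $t$. So we can choose $t_j$ with
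$$\lambda(G_{j,t_j})\ge\frac{(1-2\varepsilon)a_j-2\eta}{w_j+\varepsilon}.$$
Put $G=\bigcup_jG_{j,t_j}$. By (7),
$$\lambda(G)\ge(1-2\varepsilon)(\Lambda_1-2\varepsilon)-2\eta r/\varepsilon\ge\Lambda'.$$

For $x\in G_{j,t_j}$, let $y(x)$ be the label of $(x,t_j)$, and put $\varphi(x)=I_x\cup y(x)$. By (8), $\varphi(x)\in F$.

Suppose that $x\subseteq x'$ in $G$. If they belong to the same band, consistency gives $y(x)=y(x')$. Otherwise $x'$ belongs to a later block, and (8) gives $y(x)\subseteq y(x')$. In both cases $\varphi(x)\subseteq\varphi(x')$.

Conversely, $\varphi(x)\cap I=I_x$, so $\varphi(x)\subseteq\varphi(x')$ implies $x\subseteq x'$. Thus $\varphi$ is an induced embedding of $G$ into $F$. Identifying $\Gamma$ with $[m]$ completes the proof. ∎

## 6. Proof of Theorem 1

Fix a poset $P\notin\mathcal H$. For $m\ge2W$, let $\beta(m,W)$ be the largest Lubell mass of a family in $2^{[m]}$ that belongs to $\mathcal H$ and has all set sizes within $W$ of $\lfloor m/2\rfloor$.

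The usual averaging argument (compare [1]) gives $\beta(m+1,W)\le\beta(m,W)$. Indeed, take a family in $2^{[m+1]}$ and a random coordinate. Restrict to the sets avoiding it if $m$ is even, and to the sets containing it if $m$ is odd. Then delete that coordinate. The result lies in the required levels, and its expected Lubell mass is unchanged.

Hence $\pi_W=\lim_m\beta(m,W)$ exists. For fixed $W$, each permitted level has size $(1+o(1))N_n$, so $\mathrm{La}_W(n,\mathcal H)/N_n\to\pi_W$. The numbers $\pi_W$ are nondecreasing in $W$, and they are bounded by Lemma 4. Let $\pi$ be their limit. Clearly
$$\liminf_n\mathrm{La}(n,\mathcal H)/N_n\ge\pi.$$

Suppose that (b), with this value $\pi$, fails for some $\varepsilon$. Then there are central families $F_\nu\subseteq2^{[n_\nu]}$ with $n_\nu\to\infty$ and $\lambda(F_\nu)\ge\pi+\varepsilon$, all of whose subfamilies of at most $\nu$ sets belong to $\mathcal H$. For $\nu\ge|P|$, they are induced-$P$-free.

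Apply Theorem 3 with $\Lambda=\pi+\varepsilon$ and $\Lambda'=\pi+\varepsilon/2$. Each resulting $G$ has an induced copy in some $F_\nu$ with $\nu\ge|G|$, so $G\in\mathcal H$. Thus, for one fixed $W$, we have $\beta(m,W)\ge\pi+\varepsilon/2$ for all $m\ge2W$. This contradicts $\pi_W\le\pi$, and so (b) holds.

Only $o(N_n)$ subsets of $[n]$ have size outside $[n/4,3n/4]$. Since $|F|\le\lambda(F)N_n$, part (b) gives $\limsup_n\mathrm{La}(n,\mathcal H)/N_n\le\pi$. So the limit exists and equals $\pi$, which also proves (a). ∎

## 7. Proof of Theorem 2

We use the container lemma of Balogh, Morris and Samotij [3, Proposition 3.1]; see also Saxton and Thomason [18].

**Container lemma.** *For every $p$ and $c>0$ there is $\delta>0$ with the following property. Let $0<\tau<1$. Take a $p$-uniform hypergraph with $v$ vertices and $e>0$ edges in which, for each $\ell\in[p]$, every $\ell$-set lies in at most $c\tau^{\ell-1}e/v$ edges. Then one can assign to each vertex set $S$ with $|S|\le p\tau v$ a vertex set $f(S)$ with $|f(S)|\le(1-\delta)v$, so that every independent set is contained in some $S\cup f(S)$.*

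The greedy construction below follows the balanced supersaturation method of Morris and Saxton [16], which was combined with random intervals in [12]. Theorem 1(b) lets us run it down to the exact density.

Write $\pi=\pi(\mathcal H)$ and $N=N_n$.

**Lemma 9.** *Let $\varepsilon>0$ and $p\ge2$ satisfy Theorem 1(b). For large $n$, there is a collection of $\exp\big(O(n^{-1/(3p)}N\log^2n)\big)$ families, each of size at most $(\pi+4\varepsilon)N$, such that every family in $2^{[n]}$ belonging to $\mathcal H$ is contained in one of them.*

*Proof.* Let $V_0$ consist of the sets whose size is within $n^{0.55}$ of $n/2$. Only $o(N)$ sets lie outside $V_0$. Consider any $V\subseteq V_0$ with $|V|\ge(\pi+3\varepsilon)N$, and put
$$\rho=(\pi+3\varepsilon)N/|V|,\qquad\tau=\rho n^{-1/(3p)},\qquad\Delta_\ell=\lceil\tau^{\ell-p}\rceil\quad(\ell\in[p]).$$
Take a maximal hypergraph $\mathcal E$ on $V$ whose edges are $p$-element subfamilies not in $\mathcal H$, subject to every $\ell$-set of vertices lying in at most $\Delta_\ell$ edges. Call an $\ell$-set *saturated* if it lies in exactly $\Delta_\ell$ edges. Since $\Delta_p=1$, every edge is saturated.

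We claim that at least $\varepsilon|V|/(\pi+3\varepsilon)$ vertices are saturated. Otherwise the family $V'$ of unsaturated vertices satisfies $\rho\lambda(V')\ge\pi+2\varepsilon$.

Put $m=2\lceil n^{0.6}\rceil$ and $Q=Q(\lfloor n/2\rfloor-m/2,m)$. Keep each member of $V'\cap Q$ independently with probability $\rho$. Viewed in $Q\cong2^{[m]}$, the kept family is central. Each $A\in V'$ contributes $\rho/\binom n{|A|}$ to its expected Lubell mass.

Condition on $A$ being kept. Any other set $A'$ lies in $Q$ with probability at most $3m/n$, because a fixed element of $A\triangle A'$ must be a free coordinate of $Q$. For $\ell\ge2$, double counting shows that at most $2^p\Delta_1/\Delta_\ell\le2^{p+1}\tau^{1-\ell}$ saturated $\ell$-sets contain $A$. So the conditional probability that some saturated set containing $A$ is entirely kept is at most
$$\sum_{\ell=2}^p2^{p+1}(\rho/\tau)^{\ell-1}\frac{3m}n=O(n^{1/3-0.4})=o(1).$$
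Delete every $A$ for which this happens. In some outcome, the remaining family has Lubell mass at least $\pi+\varepsilon$ in $Q$. In particular, it has at least $\varepsilon m\ge p$ members. By Theorem 1(b) and heredity, it contains a subfamily of exactly $p$ sets that is not in $\mathcal H$. This subfamily has no saturated subset, so it can be added to $\mathcal E$. This contradiction proves the claim.

The claim gives $|\mathcal E|=\Omega(\Delta_1|V|)$. Since $\Delta_\ell\le2\tau^{\ell-1}\Delta_1$, the container lemma applies with $c$ independent of $n$ and $V$.

Every subfamily of $V$ that belongs to $\mathcal H$ is independent in $\mathcal E$. For large $n$, all these subfamilies are therefore covered by containers of size at most $(1-\delta/2)|V|$. As $\tau|V|=(\pi+3\varepsilon)n^{-1/(3p)}N$ and $|V|=O(\sqrt nN)$, the number of containers is $\exp\big(O(n^{-1/(3p)}N\log n)\big)$.

Start with $V_0$ and repeat this step inside every container of size at least $(\pi+3\varepsilon)N$. The process ends after $O(\log n)$ rounds. Finally, add the sets outside $V_0$ to every container. ∎

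Lemma 9 bounds the number of families in $\mathcal H$ by $2^{(\pi+4\varepsilon+o(1))N}$ for every $\varepsilon>0$. The subfamilies of one extremal family give the matching lower bound.

If $\mathcal H$ is defined by forbidding posets with at most $p$ elements, then Theorem 1(b) holds with this $p$ for every $\varepsilon$. By Chernoff's inequality, a given container has more than $(\pi+5\varepsilon)qN$ kept sets with probability $\exp(-\Omega(qN))$. Since $n^{-1/(3p)}\log^2n=o(q)$, a union bound over the containers proves the upper bound in the random statement. The kept members of a fixed extremal family give the lower bound. ∎

## 8. Remarks

Some restriction on set sizes is necessary in Theorem 1(b). For example, the middle level together with $[n]$ has Lubell mass $2$ and contains no weak copy of the poset $a<b,c$, whose density is $1$.

The proof does not determine the value of the limit, and the value for the diamond remains open. Because Lemma 5 uses compactness, we also obtain no explicit bound on the number of levels needed to come within $\varepsilon$ of the limit. We have not optimized the range of $q$ in Theorem 2.
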